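\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}

\begin{document}

\title[Local isometric embedding in the Janet dimension]
{Smooth Local Isometric Embedding in the Janet Dimension and the Interaction of Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

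\begin{abstract}
We prove that every smooth Riemannian manifold of dimension $n\ge4$ has, near each of its points, a smooth isometric embedding into $\R^{n(n+1)/2}$. No condition is imposed on the curvature. This establishes the conjecture of Schl\"afli in these dimensions. The embedding is a perturbation of a flat model with a generic characteristic variety. Away from the singular points of this variety, errors are removed by the linearized system. Near the singular points they are removed by the quadratic interaction of high-frequency infinitesimal bendings, whose directions are selected at random.
\end{abstract}

\maketitle

\section{Introduction}

An isometric embedding of an $n$-dimensional Riemannian manifold into Euclidean space is given locally by a solution $u$ of
\begin{equation}\label{iso}
\partial_iu\cdot\partial_ju=g_{ij},\qquad 1\le i\le j\le n .
\end{equation}
This system is determined when the target has the Janet dimension $n(n+1)/2$, which is three for surfaces. For surfaces of negative curvature the associated Gauss-Codazzi equations are hyperbolic. Hong \cite{H} used this structure to obtain smooth immersions, and Chen-Slemrod-Wang \cite{CSW} and Cao-Huang-Wang \cite{CHW} obtained $C^{1,1}$ immersions from large data by compensated compactness. Underlying such work is the question of whether the determined system can be solved at all near a point. Schl\"afli \cite{S} conjectured in 1873 that it always can; see the book \cite{HH} and the introduction of \cite{CHHW}.

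Janet \cite{J} and Cartan \cite{C} proved the conjecture for analytic metrics. For smooth surfaces it holds under various conditions on the Gauss curvature (see Lin \cite{Lin} and \cite{HH}), and a counterexample to the unrestricted statement was recently given in the preprint \cite{O}. For $n=3$ it holds at points where the curvature tensor is not zero, by the work of Bryant-Griffiths-Yang \cite{BGY}, Goodman-Yang \cite{GY} and Nakamura-Maeda \cite{NM}; see also Poole \cite{P} and Chen-Clelland-Slemrod-Wang-Yang \cite{CCSWY}. For $n=4$ it was proved in \cite{GY} for generic curvature tensors. All of these results for $n=3,4$ come from solving the linearized system. When $n\ge5$ the characteristic variety of that system has singular points which survive perturbation (\cite{BGY}, Han-Khuri \cite{HK}), and we know of no existence theorem for any open set of smooth metrics.

In this paper we prove the conjecture for \emph{all} smooth metrics in \emph{all} dimensions $n\ge4$ (Theorem \ref{main}).

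The proof rests on two observations. The first is that for $n\ge4$ an open set of linearized symbols is realized by second fundamental forms of zero curvature. Since every metric is almost flat at small scales, we may therefore work with a generic symbol whatever the metric is. The second is that the linearized system need not be solved near the singular directions. An infinitesimal bending of high frequency changes the metric at second order, and the beats between such waves supply the components that the linear symbol misses. The difficulty is that the waves also produce unwanted beats, which must stay away from the singular directions. We place the carrier waves at random on three-dimensional pieces of the characteristic variety. An error of size $\delta$ and frequency $\ell$ is then replaced by one of size about $\delta^{3/2}$ and frequency $\ell^{7/5}$. Since $7/5<3/2$, the iteration converges in $C^\infty$.

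Several ingredients are borrowed. Correcting a metric by oscillations is due to Nash \cite{N}, and leaving a positive deficit for the next stage is customary in convex integration \cite{CDS}. Gaining control by moving to an oscillating solution is in the spirit of Coron's return method \cite{Co}. The functional in four variables in Lemma \ref{flat} comes from Blekherman \cite{B}, Lemma \ref{prop} adapts H\"ormander's positive commutator argument \cite{Ho1}, and the repeated sampling in Section 4 follows the golfing scheme of Gross \cite{G}.

The plan is as follows. Section 2 rescales the system, constructs the flat model and studies its characteristic variety. Section 3 solves the linearized system away from the singular directions. Section 4 constructs the waves, and Section 5 combines them into approximate solutions. The main theorem is stated and proved in Section 6.

\section{Reformulation and the Characteristic Variety}

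Let $n\ge4$ and $m=n(n-1)/2$, and let $\mathbb S$ be the space of real symmetric $n\times n$ matrices. For small $\rho>0$ we write
$$g=I+\rho^2G,\qquad u=(x+\rho^2T,\ \rho N),\qquad U=(T,N)\in\R^n\times\R^m .$$
With $\langle U,U'\rangle=\rho^2T\cdot T'+N\cdot N'$, the system \eqref{iso} becomes
\begin{equation}\label{eq}
F(U):=2\sym\nabla T+Q(U,U)=G,
\end{equation}
where $Q(U,U')_{ij}=\frac12\langle\partial_iU,\partial_jU'\rangle+\frac12\langle\partial_jU,\partial_iU'\rangle$. Equation \eqref{eq} also makes sense for $\rho=0$. We have
\begin{equation}\label{exp}
F(U+W)=F(U)+F'(U)W+Q(W,W).
\end{equation}

\subsection{The flat model}
For linearly independent $A_1,\dots,A_n\in\mathbb S$, put $A=(A_1,\dots,A_n)$ and define $\pi_0:\mathbb S\to\R^n$ by $\pi_0E=(\tr A_aE)_{a=1}^n$.

\begin{Lemma}\label{flat}
There is a nonempty open set of tuples $A$ for which $\ker\pi_0$ has a basis $h^1,\dots,h^m$ such that $\Lambda_{ijkl}=\sum_\alpha h^\alpha_{ij}h^\alpha_{kl}$ is symmetric in all four indices.
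\end{Lemma}

\begin{proof}
Identify $\mathbb S$ with the quadratic forms. It suffices to find a linear functional $\Lambda$ on quartic forms such that the bilinear form $\Lambda(qq')$ on $\mathbb S$ is positive semidefinite, with null space spanned by the $A_a$. Indeed, we can then write $\Lambda(qq')=\sum_\alpha\tr(h^\alpha q)\tr(h^\alpha q')$ with a basis $h^\alpha$ of $\ker\pi_0$, and $\Lambda_{ijkl}=\Lambda(x_ix_jx_kx_l)$.

Suppose first that $n=4$. Consider the eight points $y=(\pm1,\pm1,\pm1,1)$, let $y^0=(1,1,1,1)$, and set
$$\Lambda_4(f)=\sum_{y\ne y^0}f(y)-\tfrac17f(y^0).$$
Every quadratic form satisfies $\sum_yy_1y_2y_3\,q(y)=0$. By the Cauchy-Schwarz inequality $\Lambda_4(q^2)\ge0$, with equality exactly when $y_1y_2y_3\,q(y)$ is constant on the seven points $y\ne y^0$. The null space $\mathcal K$ is therefore spanned by
$$A_a=x_a^2-x_4^2\quad(a=1,2,3),\qquad A_4=x_4^2+\sum_{i<j\le4}x_ix_j .$$
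On the eight points $A_4$ does not vanish and does not agree with a linear form. Hence $\mathcal K$ contains no nonzero multiple of $x_4$.

For $n>4$ add $A_a=x_a^2-x_4^2$ for $5\le a\le n$. Let $\Lambda(f)$ be the mean over all signs $s_a=\pm1$ of
$$\Lambda_4\big(f(x_1,\dots,x_4,s_5x_4,\dots,s_nx_4)\big).$$
Then $\Lambda(q^2)\ge0$, with equality exactly when all the substituted forms belong to $\mathcal K$. In that case the coefficients of $s_a$ and of $s_as_b$ $(a\ne b)$ are multiples of $x_4$ lying in $\mathcal K$, so they vanish. Thus the null space is spanned by $A_1,\dots,A_n$.

These $n$ quadrics have no common zero in $\C^n\setminus0$. The same holds for nearby tuples, which are therefore regular sequences. So the quartic part of the ideal $(A_1,\dots,A_n)$ has constant dimension, and its annihilator, which contains $\Lambda$, varies continuously with $A$. Positive definiteness on $\mathbb S/\operatorname{span}(A_a)$ is an open condition, and the lemma follows.
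\end{proof}

For such a tuple we define $U_*=(T_*,N_*)$ by
$$(T_*)_i=-\tfrac16\sum\Lambda_{ijkl}x_jx_kx_l,\qquad N_*^\alpha=\tfrac12\sum h^\alpha_{ij}x_ix_j .$$
Then $F(U_*)=0$ when $\rho=0$. We call the pair $(\rho,U)=(0,U_*)$ the \emph{model}.

\subsection{The characteristic variety}
Define the $n\times n$ matrix $P_0(\xi)$ by $P_0(\xi)\eta=(\xi^\top A_a\eta)_a$, and put
$$p_0=\det P_0,\qquad \Sigma=\{\zeta\in\R^n:\nabla p_0(\zeta)=0\}.$$
With $\partial_\zeta=\zeta\cdot\nabla$, let
$$\cW(\zeta)=\{\xi\in\R^n\setminus\Sigma:\ p_0(\xi)=\partial_\zeta p_0(\xi)=0,\ \partial_\zeta^2p_0(\xi)\ne0\}.$$

\begin{Lemma}\label{span}
The tuple $A$ in Lemma \ref{flat} can be chosen so that $\dim\Sigma\le n-4$ and, for every $\zeta\in\Sigma\setminus0$,
\begin{equation}\label{full}
\operatorname{Im}P_0(\zeta)+\operatorname{span}\{P_0(\xi)\xi:\ \xi\in\cW(\zeta)\}=\R^n .
\end{equation}
\end{Lemma}

\begin{proof}
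\emph{Step 1: Transversality.} We may exclude any proper complex algebraic set of tuples. For fixed $\xi\ne0$ the linear map $A\mapsto P_0(\xi)$ is onto. We may thus assume that $P_0$ is transversal on $\C^n\setminus0$ to the manifold of matrices of corank $k$, which has codimension $k^2$, for every $k$.

Near a point of corank $k$, the Schur complement of an invertible block is then a submersion to the $k\times k$ matrices, and $p_0$ is its determinant times a nonvanishing factor. Consequently $\Sigma$ is the real locus of corank at least two, and $\dim\Sigma\le n-4$. The real points of corank two are dense in $\Sigma\setminus0$. A point $\zeta\ne0$ of corank $k$ is a zero of $p_0$ of order $k$, and $k^2\le n-1$. If $n=4$, then $\Sigma=\{0\}$ and we are done.

\smallskip
\emph{Step 2: For each $\zeta\in\Sigma\setminus0$ there is a real point $\zeta'$ of corank two with $\partial_\zeta^2p_0(\zeta')\ne0$.}

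Let $n\ge6$. The ideal generated by the minors of $P_0$ of size $n-1$ has the expected codimension four, so its quotient ring is Cohen-Macaulay \cite{HE}. Its spectrum is smooth at the points of corank two, whose complement has codimension at least two. By Serre's criterion the ring is normal, and being graded it is a domain. An irreducible real variety is the Zariski closure of its smooth real points as soon as it has one. Hence no nonzero form of degree $n-2$ vanishes at all real points of corank two. The form $\partial_\zeta^2p_0$ is nonzero, because $p_0(s\zeta+\xi)$ has degree $n-k\ge2$ in $s$. This gives $\zeta'$.

Let $n=5$. The $5\times5$ matrices of rank at most three form a variety of degree $50$ \cite[Example 19.10]{Ha}. So there are $50$ complex projective points of corank two, and an even number of them are real. Take a real one, $\zeta'$, which is not parallel to $\zeta$. It remains to show that, for generic $A$, no pair of distinct such points has $\partial_\zeta^2p_0(\zeta')=0$. Pairs of projective points depend on eight parameters, so it suffices to show that for a fixed pair the bad tuples have codimension at least nine.

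Take $\zeta=\mathbf e_1$ and $\zeta'=\mathbf e_2$. The matrices $X=P_0(\zeta)$ and $X'=P_0(\zeta')$ are arbitrary, subject to $X\mathbf e_2=X'\mathbf e_1=:w$. The conditions that $w=0$ and that both ranks are at most three have codimension $5+2+2$. For fixed $w\ne0$, the two rank conditions define an irreducible variety of codimension eight. On it the coefficient of $s^2$ in $\det(X'+sX)$ is not identically zero: for a basis $w,w_2,\dots,w_5$, take the columns
$$X=(0,w,0,w_4,w_5),\qquad X'=(w,w_2,w_3,0,0).$$
So the codimension is at least nine in both cases.

\smallskip
\emph{Step 3: Proof of \eqref{full}.} Let $\sigma\in\R^n$ annihilate the left side, and put $A_\sigma=\sum\sigma_aA_a$. Then $A_\sigma\zeta=0$, and $\xi^\top A_\sigma\xi=0$ on $\cW(\zeta)$.

By Step 1, the Hessian $\mathcal H$ of $p_0$ at $\zeta'$ has rank four and signature $(2,2)$, and its kernel is $T_{\zeta'}\Sigma$. Since $\mathcal H(\zeta,\zeta)\ne0$, the set $Y=\{\partial_\zeta p_0=0\}$ is a smooth hypersurface near $\zeta'$. It contains $\Sigma$, and its tangent space $\{\mathcal H(\zeta,\cdot)=0\}$ is complementary to $\zeta$. Transversally to $\Sigma$, the Hessian of $p_0|_Y$ is nondegenerate and indefinite of rank three. By the Morse lemma with parameters, $\cW(\zeta)$ is near $\zeta'$ the product of $\Sigma$ and a punctured quadratic cone in $\R^3$. The velocities of the curves entering $\cW(\zeta)$ from $\zeta'$ therefore span $T_{\zeta'}Y$.

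Differentiating $\xi^\top A_\sigma\xi=0$ along these curves shows that $A_\sigma\zeta'$ annihilates $T_{\zeta'}Y$. It also annihilates $\zeta$, so $A_\sigma\zeta'=0$. Thus $\sigma^\top P_0(\zeta'+s\zeta)=0$ for all $s$. Since $p_0(\zeta'+s\zeta)\not\equiv0$, we get $\sigma=0$.
\end{proof}

We fix such a tuple $A$ from now on.

\subsection{The linearized system}
Let $B_j=\{|x|\le j/2\}$ for $1\le j\le6$. We regard these balls also as subsets of $\mathbb T^n=\R^n/2\pi\Z^n$. A trigonometric polynomial has \emph{degree} $\ell$ if its frequencies satisfy $|\zeta|\le\ell$. A large integer $k_0$ and then a small $\eps>0$ will be fixed below. A \emph{background} is a pair $(\rho,U)$ such that $U-U_*$ is a real trigonometric polynomial and
$$0\le\rho\le\eps,\qquad \|U-U_*\|_{C^{k_0}(\mathbb T^n)}\le\eps .$$
Its degree is that of $U-U_*$.

For $W=(W',W'')$ put $v_j=2W'_j+2\langle\partial_jU,W\rangle$. On $B_6$ the map $W\mapsto(v,W'')$ is a pointwise isomorphism, and
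$$F'(U)W=\sym\nabla v-2\langle\nabla^2U,W\rangle=\sym\nabla v-\Gamma v-HW''.$$
The linear maps $\Gamma$ and $H$ depend smoothly on $(\rho,\nabla U,\nabla^2U)$. For the model, $\Gamma=0$ and $HW''=2\sum W''_\alpha h^\alpha$.

Fix a right inverse $\iota$ of $\pi_0$. Let $\pi(x):\mathbb S\to\R^n$ be determined by $\pi\iota=I$ and $\pi H=0$, and set
$$Lv=\pi(\sym\nabla v-\Gamma v).$$
Let $\mathcal Lv$ be the field $W$ with the given $v$ and with $HW''=(1-\iota\pi)(\sym\nabla v-\Gamma v)$. Let $\mathcal ME$ be the field with $v=0$ and $HW''=-(1-\iota\pi)E$. Then
\begin{equation}\label{lift}
F'(U)\mathcal Lv=\iota Lv,\qquad F'(U)\mathcal ME=(1-\iota\pi)E .
\end{equation}
We also put
$$\cQ(v,v')=\pi Q(\mathcal Lv,\mathcal Lv').$$
This symmetric operator has real coefficients and is of second order in each argument. We extend it complex bilinearly.

Let $P(x,\partial)$ be the principal part of $L$, and let $p=\det P$. For the model, $L=P_0(\partial)$. Let $L^c$ be the differential operator given by the adjugate matrix of $P$. Then $LL^c$ has the scalar principal part $p(x,\partial)I$.

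\subsection{Conventions}
The parameter $\ell$ is always large. The letter $C$ denotes exponents depending only on $n$. The constants in $\lesssim$ and $O(\cdot)$ may depend on all fixed parameters, such as a prescribed accuracy or the order of a derivative. They do not depend on $\ell$, on the background, or on the indices that label waves and frequencies. We write $\|\cdot\|_k$ for the norm of $C^k(B_1)$.

For $a\le2$, we say that $f$ has \emph{frequency} $\ell^a$ if $\|f\|_k\lesssim\ell^{b+ak}$ for all $k$, with $b$ independent of $k$ and $\ell$. We use two facts about such functions without further comment.

(i) By interpolation, $\|f\|_0\lesssim\ell^{-s}$ implies $\|f\|_k\lesssim\ell^{-s+ak+1}$. An $L^2$ bound may be used instead, at the cost of a factor $\ell^C$. The same holds on the other balls.

(ii) A fixed extension operator, bounded in every $C^k$, extends $f$ from $B_1$ with support in $B_2$. If $a'>a$, truncating the spectrum of the extension at $\ell^{a'}$ causes an error $O(\ell^{-K})$ in every $C^k$, for every $K$.

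\section{Solvability away from the Singular Directions}

We need a version of the solvability theorem for operators of real principal type that allows oscillating coefficients. Let $D=-i\partial$.

\begin{Lemma}\label{prop}
Let $\cP=\tilde p(x,hD)I+hq(x,hD)$ be a matrix differential operator of order at most $n$, with $\tilde p$ real. Fix $\gamma<1$, $j\le5$ and $r,c_1>0$. Suppose that on $B_{j+1}$ the derivatives $\partial^\alpha$ of the coefficients of $\tilde p$, $\nabla_x\tilde p$ and $q$ are $O(h^{-\gamma|\alpha|})$. Suppose also that, for some $|\xi_0|\le1$ and some unit vector $\mathbf e$,
\begin{equation}\label{esc}
\mathbf e\cdot\nabla_\xi\tilde p\ge c_1,\qquad|\nabla_x\tilde p|\le\frac{c_1r}{20}\qquad\text{for }x\in B_{j+1},\ |\xi-\xi_0|\le3r .
\end{equation}
Let $\Pi_s$ be the Fourier projection onto $\{\xi:|h\xi-\xi_0|\le s\}$. Then for every $K$, all small $h$ and every $f=\Pi_rf\in L^2(\R^n)$, there is $z=\Pi_{3r}z$ with
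$$\|z\|_{L^2}\lesssim h^{-1}\|f\|_{L^2},\qquad\|\cP z-f\|_{L^2(B_j)}\lesssim h^K\|f\|_{L^2}.$$
\end{Lemma}

\begin{proof}
All norms in this proof are $L^2$ norms. By the Hahn-Banach theorem it suffices to prove, for smooth $\sigma$ supported in $B_j$, that
\begin{equation}\label{dual}
\|\Pi_r\sigma\|\lesssim h^{-1}\|\Pi_{3r}\cP^*\sigma\|+h^K\|\sigma\| .
\end{equation}
After the substitution $x=h^\gamma x'$, the usual semiclassical calculus \cite[Chapter 4]{Z} applies with parameter $h^{1-\gamma}$. In the Weyl quantization $\cP^*=\tilde p^wI+h\tilde q^w$, where $\tilde q$ satisfies the same bounds as $q$.

Let $\chi$ be smooth and nondecreasing, zero on $(-\infty,0]$, positive on $(0,\infty)$ and constant on $[1,\infty)$. Let $\chi_1$ equal one near $B_j$ and have support inside $B_{j+1}$. For $\frac32\le s\le2$ put $t=\mathbf e\cdot x$ and
$$a_s=\chi_1(x)\,e^{Rt}\,\chi\Big(s+\frac t{20}-\frac{|\xi-\xi_0|}r\Big).$$
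By \eqref{esc}, $\{\tilde p,a_s^2\}\ge2Rc_1a_s^2$, apart from a term containing $\nabla\chi_1$. That term contributes $O(h^\infty)\|\sigma\|^2$ because of the support of $\sigma$. Since $\nabla_x\tilde p$ belongs to our symbol class, the symbol of $\frac ih[\tilde p^w,(a_s^w)^2]$ is $\{\tilde p,a_s^2\}+O(h^{1-\gamma})$, and it is negligible outside the support of $a_s$.

For $s'>s$, the symbol $a_{s'}$ is elliptic on that support over a neighborhood of $B_j$. We apply the sharp G\aa rding inequality to the commutator arising from $\operatorname{Im}(\cP^*\sigma,(a_s^w)^2\sigma)$ and obtain
\begin{align*}
Rc_1\|a_s^w\sigma\|^2\le{}&h^{-1}\|a_s^w\cP^*\sigma\|\,\|a_s^w\sigma\|+c_2\|a_s^w\sigma\|^2\\
&+O(h^{1-\gamma})\|a_{s'}^w\sigma\|^2+O(h^\infty)\|\sigma\|^2 .
\end{align*}
Here $c_2$ depends on $\tilde q$ but not on $R$. For large $R$ it follows that
$$\|a_s^w\sigma\|\lesssim h^{-1}\|\Pi_{3r}\cP^*\sigma\|+h^{(1-\gamma)/2}\|a_{s'}^w\sigma\|+h^K\|\sigma\| .$$
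We iterate this over at least $2K/(1-\gamma)$ steps from $s=\frac32$ to $s=2$. Since $a_{3/2}$ is elliptic on $B_j\times\{|\xi-\xi_0|\le r\}$, we obtain \eqref{dual}.
\end{proof}

\begin{Lemma}\label{solve}
Let $c>0$, let $k_0\ge n+5$ and let $\eps$ be small. For a background of degree $\ell$ and any $K$, the following hold.

{\rm(a)} Let $\ell^{1.01}\le|\zeta|\le\ell^2$ and $\dist(\zeta,\Sigma)\ge c|\zeta|$, and let $\mathbf c\in\C^n$ be a unit vector. There is $z$ with spectrum in $\{|\xi|\le2|\zeta|\}$ and $\|z\|_{L^2}\lesssim1$ such that
$$LL^cz=\mathbf c\,e^{i\zeta\cdot x}+O(\ell^{-K})\quad\text{in }C^{n+2}(B_3).$$

{\rm(b)} Let $\varphi=\lambda(\xi\cdot x+\phi)$, where $\ell^{1.39}\le\lambda\le\ell^2$, $\frac12\le|\xi|\le2$ and $\dist(\xi,\Sigma)\ge c|\xi|$. Assume that $\phi$ is a real trigonometric polynomial of degree $\ell$ which is $O(\eps)$ in $C^{n+1}$, and that $|p(x,\nabla\varphi)|\le1$ on $B_2$. If $f$ has frequency $\ell^a$ and $1\le a<a'\le1.02$, there is $z$ of frequency $\ell^{a'}$ with
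$$\|z\|_0\lesssim\ell^C\|f\|_0,\qquad L(e^{i\varphi}z)=e^{i\varphi}f+O(\ell^{-K})\quad\text{on }B_1 .$$
\end{Lemma}

\begin{proof}
(a) Take $h=1/|\zeta|$, $\xi_0=h\zeta$ and $\cP=(h/i)^nLL^c$. Then $|\nabla p_0(\xi_0)|$ is bounded below and $\nabla_xp=O(\eps)$. So \eqref{esc} holds with $r\le\frac13$ and $c_1$ depending only on $c$. The coefficient bounds hold with $\gamma=1/1.01$. Apply Lemma \ref{prop} to $\Pi_r(\chi\mathbf c\,e^{i\zeta\cdot x})$, where $\chi$ is a fixed cutoff equal to one on $B_3$.

(b) Take $h=\ell^{-a'}$ and $\cP=i^{-n}h\lambda^{1-n}e^{-i\varphi}LL^ce^{i\varphi}$. This operator has the required form, with $\gamma=1/a'$ and
$$\tilde p(x,\eta)=\int_0^1\eta\cdot\nabla_\xi p\Big(x,\ \xi+\nabla\phi+\frac{s\eta}{h\lambda}\Big)ds .$$
Indeed, the remaining terms are $h\lambda^{1-n}p(x,\nabla\varphi)$ and bounded multiples of $h\lambda^{1-n+k}D^\beta$ with $k+|\beta|\le n-1$, and we put them into $hq$. Since $h\lambda\to\infty$, condition \eqref{esc} holds with $\xi_0=0$ and $r=1$. Apply Lemma \ref{prop} to the truncated extension of $f$. If $z_0$ is the solution, take $z=i^{-n}h\lambda^{1-n}e^{-i\varphi}L^c(e^{i\varphi}z_0)$.
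\end{proof}

\section{Construction of the Waves}

\subsection{Patches and frames}
Let $\zeta^0\in\Sigma$ and $\xi^0\in\cW(\zeta^0)$ be unit vectors. Choose orthonormal coordinates $x=(t,y)$ with the $t$-axis along $\nabla p_0(\xi^0)$. Near $\xi^0$, the variety $p_0=0$ is a graph $\xi(\eta)=(\tau(\eta),\eta)$. We have $\xi^0=\xi(\eta^0)$ and $\zeta^0=(0,\nu^0)$, and at $\eta^0$
$$\nabla\tau=0,\qquad\nabla^2\tau(\nu^0,\nu^0)\ne0 .$$
Since $\dim\Sigma\le n-4$, a generic triple $\eta_1,\eta_2,\eta_3\in\R^{n-1}$ is independent and satisfies
$$\nabla^2\tau(\nu^0,\eta_1)\ne0,\qquad\Sigma\cap\big(\{0\}\times\operatorname{span}(\eta_1,\eta_2,\eta_3)\big)=\{0\}.$$
Put $\eta(\theta)=\eta^0+\sum\theta_i\eta_i$ for $\theta=(\theta_1,\theta')$ in a small cube $\Theta$ about $0$. We call $\xi(\eta(\Theta))$ a \emph{patch}. Its points, their pairwise sums and their pairwise differences lie in a closed cone that meets $\Sigma$ only at $0$.

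By the implicit function theorem, the relation
\begin{equation}\label{kappa}
\kappa=\big(\nu\cdot\nabla\tau(\eta(\theta)),\ \nu\big)
\end{equation}
determines $\theta_1$ as a smooth function of $(\kappa,\theta')$, homogeneous of degree zero in $\kappa$. Here $\kappa$ ranges over a conic neighborhood $\mathcal C$ of $\zeta^0$, and $\theta'$ over a small square $\Theta'$. Moreover $d\kappa=J\,d\theta_1d\nu$, with $J$ comparable to $|\nu|$.

For each $\zeta^0$ choose finitely many $\xi^0$ that realize \eqref{full}. Take their patches, and a closed conic neighborhood $\mathcal C'$ of $\zeta^0$ inside all their cones $\mathcal C$, so small that this spanning property is stable under the resulting perturbations. Finitely many cones $\mathcal C'$ cover a conic neighborhood of $\Sigma\setminus0$, and we keep only the corresponding patches. Fix $c\in(0,\frac14)$ with the following two properties. Every $\zeta$ with $\dist(\zeta,\Sigma)<c|\zeta|$ lies in one of the cones $\mathcal C'$. Every point, sum or difference $\omega$ from a single patch satisfies $\dist(\omega,\Sigma)\ge6c|\omega|$. If $\Sigma=\{0\}$, there are no patches.

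\begin{Definition}
The \emph{targets} of level $\ell$ are the functions $f=e^{i\zeta\cdot x}\mathbf e_a$ with $\zeta\in\Z^n$, $|\zeta|\le\ell^{1.02}$ and $1\le a\le n$. A \emph{frame} of level $\ell$ consists of at most $\ell^2$ carrier waves $V_j=e^{i\varphi_j}w_j$ and, for each target $f$, of functions $v_f$ and $Z_{j,f}=e^{i\varphi_j}z_{j,f}$, such that:
\begin{itemize}
\item[(F.1)] $\varphi_j=\lambda_j(\xi_j\cdot x+\phi_j)$, where $\ell^{1.39}\le\lambda_j\lesssim\ell^{1.39}$, the vector $\xi_j$ lies in a patch, and $\phi_j$ is a real trigonometric polynomial of degree $\ell^{1/2}$ which is $O(\eps)$ in $C^{n+1}$;
\item[(F.2)] if $\Phi=\varphi_j+\varphi_{j'}$, or $\Phi=\varphi_j-\varphi_{j'}$ with $j\ne j'$, then the corresponding vector $\omega=\lambda_j\xi_j\pm\lambda_{j'}\xi_{j'}$ satisfies
$$|\omega|\ge\ell^{1.03},\qquad\dist(\omega,\Sigma)\ge5c|\omega|,\qquad\sup_{\R^n}|\nabla\Phi-\omega|\le c|\omega|;$$
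\item[(F.3)] $w_j$, $z_{j,f}$ and $v_f$ are trigonometric polynomials of size $O(\ell^C)$, the first of degree $\ell^{1/2}$ and the other two of degree $O(\ell+|\zeta|)$.
\end{itemize}
The \emph{defect} of the frame for a given background is the largest of the sup norms of $p(x,\nabla\varphi_j)$ on $B_2$ and of
\begin{equation}\label{defect}
LV_j,\qquad LZ_{j,f},\qquad Lv_f+\sum_j\cQ(Z_{j,f},\overline{V_j})-f
\end{equation}
on $B_1$. Its \emph{mean stress} is the real vector field $S=2\sum_j\cQ(V_j,\overline{V_j})$.
\end{Definition}

If the background is changed from $(\rho,U)$ to $(\rho',U')$, the defect and the mean stress of a fixed frame change by
\begin{equation}\label{stable}
O(\ell^C)\big(|\rho-\rho'|+\|U-U'\|_{C^4(\mathbb T^n)}\big).
\end{equation}

\subsection{Existence of frames}

\begin{Theorem}\label{frame}
Let $M$ be given. If $k_0$ is large and then $\eps$ is small, every background has, for all large $\ell$, a frame of level $\ell$ with defect at most $\ell^{-M-1}$. The exponent in {\rm(F.3)} does not depend on $M$. For the model, the mean stress can be taken within $\ell^{-M-2}$ of a constant vector on $B_1$.
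\end{Theorem}

\begin{proof}
Only finitely many derivatives of the background are used. Let $k$ be large in terms of $M$, and let $k_0$ be large in terms of $k$.

\smallskip
\emph{Step 1: Beats of two waves.} Fix a patch, a number $\lambda$ with $\ell^{1.39}\le\lambda\lesssim\ell^{1.39}$, and $\mu\in[\ell,\ell^{1.03}]$. Solve $p(x,\nabla\varphi)=0$ with $\varphi|_{t=0}=\eta\cdot y$ by characteristics, on the branch near $\xi(\eta)$. This characteristic is simple. Geometric optics \cite{L}, that is, the solution of finitely many transport equations along the same curves, gives
$$V(x,\eta)=\lambda^{-2}e^{i\lambda\varphi(x,\eta)}a(x,\eta,\lambda^{-1}),\qquad LV=O(\lambda^{-k})\quad\text{on }B_5 .$$
For the model, $\varphi=\xi(\eta)\cdot x$ and $a=r(\eta)$ is a unit null vector of $P_0(\xi(\eta))$. In general $\varphi$ and $a$ differ from these by $O(\eps)$ in $C^k$, jointly in all variables. For $\eta=\eta(\theta)$ and $|\nu|\le4\mu$ we have
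$$\cQ\big(V(\cdot,\eta+\nu/\lambda),\overline{V(\cdot,\eta)}\big)=b\,e^{i\psi},\qquad
\psi=\nu\cdot\int_0^1\nabla_\eta\varphi(x,\eta+s\nu/\lambda)\,ds .$$
The amplitude $b$ is a smooth function of $(x,\theta,\nu/\lambda,1/\lambda)$, and
\begin{equation}\label{b}
b=b_0(\eta)P_0(\xi(\eta))\xi(\eta)+O(\eps+\mu/\lambda),\qquad b_0>0 .
\end{equation}
Here $b_0=|H^{-1}\sym(\xi\otimes r)|^2$, computed for the model.

Fix $\theta'$ and use the variable $\kappa$ of \eqref{kappa}. Then $b$ is a symbol of order zero in $\kappa$, and $\psi-x\cdot\kappa$ is a symbol of order one with seminorms $O(\eps+\mu/\lambda)$. For such a phase and an amplitude $b$ of order zero with compact $x$-support, put
$$\mathcal T_bf(x)=(2\pi)^{-n/2}\int e^{i\psi(x,\kappa)}b(x,\kappa)f(\kappa)\,d\kappa .$$
We recall two standard facts \cite{Ho2}. The operator $\mathcal T_b$ is bounded on $L^2$. The operator $\mathcal T_b\mathcal T_{b'}^*$ is pseudodifferential, with principal symbol $b\,\overline{b'}\,|\det\psi_{x\kappa}|^{-1}$ evaluated where $\nabla_x\psi=\zeta$. Both follow from the substitution $\zeta=\int_0^1\nabla_x\psi(x'+s(x-x'),\kappa)\,ds$ in the kernel of $\mathcal T_b\mathcal T_{b'}^*$, which needs neither homogeneity nor more than finitely many derivatives.

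Let $\beta(x,\kappa)$ be a cutoff of order zero supported in $B_5\times(\mathcal C\cap\{1\le|\kappa|\le4\mu\})$. We take it equal to one for $x\in B_4$, $2\le|\kappa|\le2\mu$ and $\kappa$ in a fixed conic neighborhood of $\mathcal C'$. Let $\cN$ be the mean of $\mathcal T_{\beta b}\mathcal T_\beta^*$ over $\theta'\in\Theta'$. For $\zeta\in\mathcal C'$ with $4\le|\zeta|\le\mu$, and for a scalar function $\alpha$ bounded in $C^k$,
\begin{equation}\label{symbol}
e^{-i\zeta\cdot x}\cN(\alpha e^{i\zeta\cdot x})=s(x,\zeta)\alpha+O(|\zeta|^{-1})\quad\text{in }C^{n+2}(B_3).
\end{equation}
By \eqref{b}, the vector $s(x,\zeta)$ is close to $b_0(\eta^0)P_0(\xi^0)\xi^0$.

Now return to the variables $(\theta,\nu)$. With $V_\theta=V(\cdot,\eta(\theta))$, we have on $B_3$
\begin{equation}\label{integral}
\cN f=\int_\Theta\cQ(Z_\theta,\overline{V_\theta})\,d\theta,\qquad
Z_\theta=\int\gamma(\theta,\nu)V(\cdot,\eta(\theta)+\nu/\lambda)\,d\nu .
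\end{equation}
The density $\gamma$ is $J\,\mathcal T_\beta^*f(\kappa)$ times a bounded cutoff. Therefore
$$|\gamma|\lesssim\mu\|f\|_{L^2},\qquad\iint|\gamma|^2\,d\theta\,d\nu\lesssim\mu\|f\|^2_{L^2}.$$
For fixed $\theta$ and $t$, we apply the $L^2$ bound above in the $n-1$ variables $y$. This yields
\begin{equation}\label{square}
\int_\Theta\|\cQ(Z_\theta,\overline{V_\theta})\|^2_{L^2(B_3)}\,d\theta\lesssim\mu\|f\|_{L^2}^2 .
\end{equation}

\smallskip
\emph{Step 2: Inversion with a continuum of waves.} Let $\cN_i$ be the operator of the $i$-th patch; the patches may have different values of $\lambda$. Let $R_0$ be a large constant. For $\zeta\in\Z^n$ with $|\zeta|\le\mu$ and $\mathbf c\in\C^n$, we construct $v_\zeta$, $\alpha_{i,\zeta}$ and $r_\zeta$, linear in $\mathbf c$, such that on $B_3$
\begin{gather*}
Lv_\zeta+\sum_i\cN_i(\alpha_{i,\zeta}e^{i\zeta\cdot x})=(\mathbf c+r_\zeta)e^{i\zeta\cdot x},\\
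\|r_\zeta\|_{C^{n+2}(B_3)}\lesssim\frac{|\mathbf c|}{R_0+|\zeta|},
\end{gather*}
with a constant independent of $R_0$. There are three cases.

If $|\zeta|\ge R_0$ and $\dist(\zeta,\Sigma)<c|\zeta|$, choose a cone $\mathcal C'$ containing $\zeta$. The columns of $P(x,\zeta/|\zeta|)$ and the vectors $s_i(x,\zeta)$ of its patches span $\C^n$, uniformly. Write $\mathbf c=iP(x,\zeta/|\zeta|)a_\zeta+\sum s_i\alpha_{i,\zeta}$ with smooth bounded coefficients, take $v_\zeta=|\zeta|^{-1}a_\zeta e^{i\zeta\cdot x}$, and use \eqref{symbol}.

If $|\zeta|\ge R_0$ and $\dist(\zeta,\Sigma)\ge c|\zeta|$, take $\alpha_{i,\zeta}=0$. Truncate $U-U_*$ smoothly at degree $|\zeta|^{1/2}$, and take $v_\zeta=L^cz$ from Lemma \ref{solve}(a) for the truncated background. Restoring the original coefficients changes $r_\zeta$ by $O(|\zeta|^{C-k_0/2})$.

If $|\zeta|<R_0$, take $\alpha_{i,\zeta}=0$ and a fixed smooth solution of $P_0(\partial)v_\zeta=\mathbf c\,e^{i\zeta\cdot x}$, which exists because $p_0\not\equiv0$. The bound on $r_\zeta$ holds once $\eps$ is small in terms of $R_0$.

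For a trigonometric polynomial $q$ of degree $\mu$, apply this with $\mathbf c=\hat q(\zeta)$ and set $\mathcal Rq=\chi\sum r_\zeta e^{i\zeta\cdot x}$. Here $\chi$ is supported in $B_3$ and equals one on $B_2$. Expanding $\chi r_\zeta$ in a Fourier series in $x$, we find for large $R_0$ that
$$\|\mathcal Rq\|_{L^2}\le\tfrac12\|q\|_{L^2},\qquad\|\mathcal Rq\|_{H^1}\lesssim\|q\|_{L^2}.$$
Let $\Pi$ be the orthogonal projection onto degree $\mu$. Given $f$ of degree $\mu$, solve $q+\Pi\mathcal Rq=f$ by a Neumann series. Put $v=\sum v_\zeta$ and $f_i=\sum\alpha_{i,\zeta}e^{i\zeta\cdot x}$. The same Fourier expansion gives $\|f_i\|_{L^2(B_5)}\lesssim\|f\|_{L^2}$. On $B_2$ the remaining error is $(1-\Pi)\mathcal Rq$, so
\begin{equation}\label{inverse}
\Big\|Lv+\sum_i\cN_if_i-f\Big\|_{L^2(B_2)}\lesssim\mu^{-1}\|f\|_{L^2}.
\end{equation}

\smallskip
\emph{Step 3: Random sampling.} Divide $\Theta$ into equal cubes of side $d$ comparable to $\ell^{-0.35}$. In each cube choose a point $\theta_j$, uniformly and independently. Keep $\theta_j$ if no other chosen point lies within distance $d/4$. Given $\theta_j$, this happens with a probability $\varpi(\theta_j)\ge\frac12$. Put
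$$Y_j=d^3\varpi(\theta_j)^{-1}\cQ(Z_{\theta_j},\overline{V_{\theta_j}})$$
if $\theta_j$ is kept, and $Y_j=0$ otherwise. The expectation of $\sum Y_j$ is the integral in \eqref{integral}. Two terms are independent unless their cubes are within a bounded multiple of $d$ of each other. By \eqref{square}, for the $i$-th patch,
\begin{equation}\label{variance}
\mathbb E\Big\|\sum_jY_j-\cN_if_i\Big\|^2_{L^2(B_2)}\lesssim d^3\mu\|f_i\|_{L^2}^2\lesssim\ell^{-0.02}\|f\|^2_{L^2}.
\end{equation}

\smallskip
\emph{Step 4: Repetition.} Suppose $\|f\|_{L^2}\le\ell^C$. Consider $v$, the amplitudes $e^{-i\lambda\varphi(\cdot,\eta(\theta_j))}Z_{\theta_j}$, and the residual $f-Lv-\sum Y_j$, the sum being over all patches. Each is a superposition, with total mass $O(\ell^C)$, of functions $ae^{i\psi}$ in which $\psi$ is real and $a$ and $\nabla\psi/\mu$ are bounded in $C^{k-C}$. Multiply by a fixed cutoff supported in $B_2$ and equal to one on $B_1$. By integration by parts, the product differs from its Fourier truncation at a large fixed multiple of $\mu$ by $O(\ell^{C-k})$ in $C^2$.

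Apply Steps 2 and 3 to every target, with $\mu=\ell+|\zeta|$ and with one sample common to all targets. By \eqref{inverse} and \eqref{variance}, there is a sample for which the sum of the squared $L^2$ norms of the residuals is $O(\ell^{-0.02})$ times that of the targets. Cut off and truncate the residuals as above, and repeat with a new sample. In each round $\mu$ grows by a bounded factor. After a number of rounds depending only on $M$ and $n$, all residuals are $O(\ell^{-M-2})$ in sup norm. For the different pairs (round, patch) we use different values $\lambda=R_1^s\ell^{1.39}$, $s=0,1,2,\dots$, where $R_1$ is a large constant.

Take as carriers the waves $V_{\theta_j}$ kept in all rounds. Take as $Z_{j,f}$ the corresponding waves $d^3\varpi(\theta_j)^{-1}Z_{\theta_j}$, and as $v_f$ the sum of the functions $v$. Finally, cut off and truncate the amplitudes and $v_f$ at the degrees in (F.3). Cut off $\varphi(x,\eta)-\xi(\eta)\cdot x$ outside $B_3$ and truncate it smoothly at degree $\ell^{1/2}$. This changes the defect by $O(\ell^{C-k/2})$, which is admissible. Properties (F.1) and (F.3) now hold. For the model, the carriers before truncation are plane waves and $\cQ$ has constant coefficients, which gives the last assertion of the theorem.

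It remains to verify (F.2). For waves with different $\lambda$ it holds because $R_1$ is large and $\eps$ is small. For a sum of phases from the same sample it follows from the choice of $c$. For a difference from the same sample, $|\omega|$ is comparable to $\lambda|\theta_j-\theta_{j'}|\gtrsim\ell^{1.04}$. Moreover $|\nabla\Phi-\omega|\lesssim\eps\lambda|\theta_j-\theta_{j'}|$, because $\varphi$ is close to its model value jointly in $(x,\eta)$. This completes the proof.
\end{proof}

\section{Approximate Solutions}

A frame has only a fixed accuracy. We now show that it solves the quadratic problem to any accuracy.

\begin{Theorem}\label{step}
There is $M$, depending only on $n$, with the following property. Consider a background of degree $\ell$ and a frame of level $\ell$, with defect at most $\ell^{-M}$ and mean stress $S$. Let $E:B_1\to\mathbb S$ have frequency $\ell$ and satisfy $\|E-\iota S\|_0\le\ell^{-M}$. Then for every $K$ there are real fields $W_1,W_2$, of frequency $\ell^{1.39}$ and of size $O(\ell^C)$, such that on $B_1$
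$$F'(U)W_1=O(\ell^{-K}),\qquad F'(U)W_2+Q(W_1,W_1)=E+O(\ell^{-K}).$$
\end{Theorem}

\begin{proof}
In this proof a \emph{negligible} error is one that is $O(\ell^{-K'})$, where $K'$ is fixed much larger than $K$.

\smallskip
\emph{Step 1: The diagonal terms.} We seek $X_j=e^{i\varphi_j}(w_j+z_j)$ and a real $v$ for which all $LX_j$ and
$$r=\pi E-Lv-2\sum_j\cQ(X_j,\overline{X_j})$$
are negligible. The phases $\varphi_j$ cancel in $r$. Hence $r$ has frequency $\ell^a$, $a\ge1$, whenever $v$ and the $z_j$ do.

Start with $v=0$, and choose $z_j$ by Lemma \ref{solve}(b) so that $LX_j$ is negligible. Then $z_j$ and $r$ are $O(\ell^{C-M})$, and we may assume that they have frequency $\ell^{1.01}$.

Suppose that $v$ and the $z_j$ have frequency $\ell^a$ with $a<1.02$, and that $\|r\|_0\lesssim\ell^{-s}$. Choose $a<a'<a''<1.02$. Up to a negligible error, $r=\sum_fc_ff$, where $f$ runs over the targets with $|\zeta|\le\ell^{a'}$ and $|c_f|\lesssim\ell^{-s}$. Set
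$$v'=\operatorname{Re}\sum_fc_fv_f,\qquad z_j'=\tfrac14\sum_fc_fz_{j,f}.$$
By (F.3), these functions have frequency $\ell^{a'}$ and size $O(\ell^{C-s})$. By \eqref{defect} and Lemma \ref{solve}(b), we can make $L(e^{i\varphi_j}z_j')$ negligible by changing $z_j'$ by a function of frequency $\ell^{a''}$ and size $O(\ell^{C-M-s})$.

Add $v'$ to $v$ and $X_j'=e^{i\varphi_j}z'_j$ to $X_j$. The new residual is
$$r-Lv'-4\operatorname{Re}\sum_j\cQ(X_j',\overline{X_j})-2\sum_j\cQ(X_j',\overline{X_j'}).$$
By \eqref{defect}, up to a negligible error its size is
$$O\Big(\ell^{C-s}\big(\ell^{-M}+\max_j\|z_j\|_2+\ell^{-s}\big)\Big).$$
Throughout the process the inner bracket is $O(\ell^{C-M})$. We fix $M$ so large that each step gains a factor $\ell^{-1}$. After a number of steps depending on $K$, the residual is negligible, and $v$ and the $z_j$ still have frequency $\ell^{1.02}$.

\smallskip
\emph{Step 2: The other terms.} Put $X=\sum_j(X_j+\overline{X_j})$. The difference
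$$\cQ(X,X)-2\sum_j\cQ(X_j,\overline{X_j})$$
is a sum of $O(\ell^4)$ terms $be^{i\Phi}$. Here $\Phi$ is as in (F.2), and $b$ has frequency $\ell^{1.02}$ and size $O(\ell^C)$. Extend $b$ with support in $B_2$, and expand $be^{i\Phi}$ in a Fourier series.

By (F.1), (F.2) and Bernstein's inequality, $|\nabla^{k+1}\Phi|\lesssim|\omega|\ell^{k}$. If $|\zeta-\omega|\ge2c|\omega|$, each integration by parts in the Fourier coefficient at $\zeta$ gains a factor $\ell^{1.02}/|\zeta-\omega|$. These coefficients therefore have a negligible sum. The other frequencies satisfy
$$\tfrac12\ell^{1.03}\le|\zeta|\lesssim\ell^{1.39},\qquad\dist(\zeta,\Sigma)\ge c|\zeta|,$$
so Lemma \ref{solve}(a) applies to each of them. Subtract the real parts of the resulting solutions from $v$. We obtain a real $\tilde v$, of frequency $\ell^{1.39}$ and size $O(\ell^C)$, with
$$L\tilde v+\cQ(X,X)=\pi E+O(\ell^{-K}).$$
By \eqref{lift}, the fields
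$$W_1=\mathcal LX,\qquad W_2=\mathcal L\tilde v+\mathcal M\big(E-Q(W_1,W_1)\big)$$
have the required properties.
\end{proof}

\section{Main Theorem and Its Proof}

\begin{Theorem}[Main Theorem]\label{main}
Let $g$ be a $C^\infty$ Riemannian metric on a manifold of dimension $n\ge4$. Then every point has a neighborhood that admits a $C^\infty$ isometric embedding into $\R^{n(n+1)/2}$.
\end{Theorem}

\begin{proof}
Fix $M$ as in Theorem \ref{step}. Then fix $k_0$ and $\eps$ as in Theorem \ref{frame} and Lemma \ref{solve}. We use the parameters
$$\ell_{j+1}=\ell_j^{1.4},\qquad\delta_j=\ell_j^{-K_j},\qquad K_{j+1}\in\{K_j,K_j+1\},$$
where $K_0$ is large in terms of $n$, $M$ and $k_0$, and $\ell_0$ is then taken large. We construct backgrounds $(\rho,U_j)$ of degree $\ell_j$, and frames of level $\ell_j$ with defect at most $\ell_j^{-M}$ and mean stress $S_j$, such that
\begin{equation}\label{ind}
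\|G-F(U_j)-\delta_j\iota S_j\|_0\le\delta_j\ell_j^{-M-1}.
\end{equation}

\smallskip
\emph{Step 1: The initial data.} Let $U_0=U_*$, and take the frame of level $\ell_0$ that Theorem \ref{frame} provides for the model. Its mean stress is within $\ell_0^{-M-2}$ of a constant vector $\mathbf s$, and $\delta_0|\mathbf s|\le1$.

Choose a chart centered at the given point with $g(0)=I$, and put $\Xi=(I+\rho^2\delta_0\iota\mathbf s)^{1/2}$. After a linear change of coordinates and a dilation of the target, it suffices to embed the metric $\Xi\,g(\rho^3\Xi x)\,\Xi$ near $0$. This metric equals $I+\rho^2G$, where
$$G=\delta_0\iota\mathbf s+O(\rho)\quad\text{in every }C^k(B_1).$$
In particular, each $\|G\|_k$ is bounded independently of $\ell_0$ and $\rho$. Also $F(U_*)=O(\rho^2)$. We choose $\rho>0$ last, so small that by \eqref{stable} the defect is at most $\ell_0^{-M}$ and \eqref{ind} holds for $j=0$.

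\smallskip
\emph{Step 2: The inductive step.} Write $\ell=\ell_j$ and $\delta=\delta_j$. By Theorem \ref{frame}, the background $(\rho,U_j)$ has a frame of level $\ell_{j+1}$ with defect at most $\ell_{j+1}^{-M-1}$. Let $S'$ be its mean stress for this background. It has size $O(\ell^C)$, and it has frequency $\ell$ because $\ell_{j+1}^{1/2}\le\ell$. Put
$$E=\delta^{-1}\big(G-F(U_j)-\delta_{j+1}\iota S'\big).$$
Then $E$ has frequency $\ell$. Since $\delta_{j+1}/\delta\le\ell^{-0.4K_0}$, it follows from \eqref{ind} that $\|E-\iota S_j\|_0\le\ell^{-M}$.

Apply Theorem \ref{step} with the frame of level $\ell$ and with $K=2K_j$. Extend $\delta^{1/2}W_1+\delta W_2$ to the torus, truncate it at degree $\ell_{j+1}$, and add it to $U_j$. This defines $U_{j+1}$. The truncation error is smaller than any power of $\ell^{-1}$, because $1.39<1.4$.

The implied constants in this step depend on $K_j$. They are absorbed by one more power of $\ell$ once $\ell$ exceeds a threshold $\ell(K_j)$, which does not otherwise depend on $j$, $\ell_0$ or $\rho$. By \eqref{exp} and Bernstein's inequality we then have
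\begin{gather}
\|G-F(U_{j+1})-\delta_{j+1}\iota S'\|_0\le\delta^{3/2}\ell^C,\label{newerror}\\
\sup_{\mathbb T^n}|\partial^\alpha(U_{j+1}-U_j)|\le\delta^{1/2}\ell^{C+1.4|\alpha|}\quad\text{for all }\alpha.\label{increment}
\end{gather}
For large $K_0$ we have
$$1.5K_j-C\ge1.4\,(K_j+M+3),$$
so the right side of \eqref{newerror} is at most $\delta_{j+1}\ell_{j+1}^{-M-2}$. Also for large $K_0$, \eqref{increment} gives $\|U_{j+1}-U_j\|_{C^{k_0}}\le\ell_j^{-1}$. The sum of these numbers is less than $\eps$, so $(\rho,U_{j+1})$ is a background. Finally, by \eqref{stable} and \eqref{increment}, passing from $U_j$ to $U_{j+1}$ changes the defect and the mean stress of the new frame by at most $\ell_{j+1}^{-M-2}$. This proves the inductive statement for $j+1$.

\smallskip
\emph{Step 3: Convergence.} Take $\ell_0\ge\ell(K_0)$. Set $K_{j+1}=K_j+1$ if $\ell_{j+1}\ge\ell(K_j+1)$, and $K_{j+1}=K_j$ otherwise. Then $\ell_j\ge\ell(K_j)$ for every $j$, and $K_j\to\infty$. By \eqref{increment}, $U_j$ converges in every $C^k(B_1)$ to a smooth map $U=(T,N)$. By \eqref{ind}, $F(U)=G$ on $B_1$.

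Hence $u=(x+\rho^2T,\rho N)$ is a smooth isometric immersion of the metric $I+\rho^2G$ into $\R^{n+m}=\R^{n(n+1)/2}$. Its restriction to a small neighborhood of the origin is an embedding.
\end{proof}

\begin{Remark}
The assumption $n\ge4$ enters through Lemma \ref{flat}. Our argument does not decide the conjecture for $n=3$ at a point where the curvature tensor vanishes.
\end{Remark}

\begin{thebibliography}{99}

\bibitem{B} G. Blekherman, Nonnegative polynomials and sums of squares, \emph{J. Amer. Math. Soc.} 25 (2012), 617--635.

\bibitem{BGY} R. Bryant, P. Griffiths and D. Yang, Characteristics and existence of isometric embeddings, \emph{Duke Math. J.} 50 (1983), 893--994.

\bibitem{CHHW} W. Cao, Q. Han, F. Huang and D. Wang, The isometric immersion of negatively curved surfaces with finite total curvature, arXiv:2308.02832.

\bibitem{CHW} W. Cao, F. Huang and D. Wang, Isometric immersion of surface with negative Gauss curvature and the Lax-Friedrichs scheme, arXiv:1509.08584.

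\bibitem{C} \'E. Cartan, Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien, \emph{Ann. Soc. Polon. Math.} 6 (1927), 1--7.

\bibitem{CCSWY} G.-Q. Chen, J. Clelland, M. Slemrod, D. Wang and D. Yang, Isometric embedding via strongly symmetric positive systems, \emph{Asian J. Math.} 22 (2018), 1--40.

\bibitem{CSW} G.-Q. Chen, M. Slemrod and D. Wang, Isometric immersions and compensated compactness, \emph{Comm. Math. Phys.} 294 (2010), 411--437.

\bibitem{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi, Jr., $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings, in \emph{Nonlinear Partial Differential Equations}, Abel Symp. 7, Springer, 2012, 83--116.

\bibitem{Co} J.-M. Coron, \emph{Control and Nonlinearity}, Amer. Math. Soc., 2007.

\bibitem{GY} J. Goodman and D. Yang, Local solvability of nonlinear partial differential equations of real principal type, preprint, 1988.

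\bibitem{G} D. Gross, Recovering low-rank matrices from few coefficients in any basis, \emph{IEEE Trans. Inform. Theory} 57 (2011), 1548--1566.

\bibitem{HH} Q. Han and J.-X. Hong, \emph{Isometric Embedding of Riemannian Manifolds in Euclidean Spaces}, Amer. Math. Soc., 2006.

\bibitem{HK} Q. Han and M. Khuri, The linearized system for isometric embeddings and its characteristic variety, \emph{Adv. Math.} 230 (2012), 263--293.

\bibitem{Ha} J. Harris, \emph{Algebraic Geometry: A First Course}, Springer, 1992.

\bibitem{HE} M. Hochster and J. A. Eagon, Cohen-Macaulay rings, invariant theory, and the generic perfection of determinantal loci, \emph{Amer. J. Math.} 93 (1971), 1020--1058.

\bibitem{H} J.-X. Hong, Realization in $\R^3$ of complete Riemannian manifolds with negative curvature, \emph{Comm. Anal. Geom.} 1 (1993), 487--514.

\bibitem{Ho1} L. H\"ormander, On the existence and the regularity of solutions of linear pseudo-differential equations, \emph{Enseign. Math.} 17 (1971), 99--163.

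\bibitem{Ho2} L. H\"ormander, Fourier integral operators I, \emph{Acta Math.} 127 (1971), 79--183.

\bibitem{J} M. Janet, Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien, \emph{Ann. Soc. Polon. Math.} 5 (1926), 38--43.

\bibitem{L} P. D. Lax, Asymptotic solutions of oscillatory initial value problems, \emph{Duke Math. J.} 24 (1957), 627--646.

\bibitem{Lin} C.-S. Lin, The local isometric embedding in $\R^3$ of two-dimensional Riemannian manifolds with Gaussian curvature changing sign cleanly, \emph{Comm. Pure Appl. Math.} 39 (1986), 867--887.

\bibitem{NM} G. Nakamura and Y. Maeda, Local smooth isometric embeddings of low-dimensional Riemannian manifolds into Euclidean spaces, \emph{Trans. Amer. Math. Soc.} 313 (1989), 1--51.

\bibitem{N} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954), 383--396.

\bibitem{O} OpenAI, A smooth metric with no local isometric immersion into three-space, preprint, September 2026, \texttt{github.com/openai/math}.

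\bibitem{P} T. E. Poole, The local isometric embedding problem for 3-dimensional Riemannian manifolds with cleanly vanishing curvature, \emph{Comm. Partial Differential Equations} 35 (2010), 1802--1826.

\bibitem{S} L. Schl\"afli, Nota alla memoria del sig. Beltrami, ``Sugli spazii di curvatura costante'', \emph{Ann. Mat. Pura Appl.} (2) 5 (1871--1873), 178--193.

\bibitem{Z} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
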